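\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bV}{\mathbf V}
\newcommand{\Ent}{\mathbb H}
\newcommand{\Inf}{\mathbb I}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\Der}{Der}

\title[Extension theorems at even exponents]{Extension theorems at even exponents and additive energy for arbitrary algebraic varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $q^\varepsilon$, the $L^p-L^r$ norm of the extension operator of every variety of bounded degree in $\F_q^d$, for all $1\le p\le 2$ and all even $r$, when the characteristic is large. The norm is given by testing on the intersections of the variety with affine subspaces. For varieties whose dimension divides $d$, we deduce a necessary and sufficient condition for the extension estimates to hold in the whole interior of the range allowed by the conditions of Mockenhaupt and Tao. As an application, we find the sharp exponent for the additive energy of finite subsets of a variety in large positive characteristic.
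\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Given a submanifold of $\mathbb R^d$ with surface measure $d\sigma$, Stein's extension problem asks for which $p$ and $r$ the map $f\mapsto(fd\sigma)^\vee$ is bounded from $L^p(d\sigma)$ to $L^r(\mathbb R^d)$. The basic obstruction is Knapp's example, in which $f$ is the characteristic function of the part of the manifold lying in a thin box. For a general manifold it is difficult to decide whether such examples are the only obstruction, even when $p=2$. The sharp $L^2$ theory for surfaces of finite type in $\mathbb R^3$ already occupies the monograph of Ikromov and M\"uller (\cite{IM16}).\\

Mockenhaupt and Tao (\cite{MT04}) posed the extension problem for algebraic varieties over finite fields. For a variety of dimension $s$ in $\F_q^d$ they found the necessary conditions
\begin{equation}\label{MTrange}
r\ge \frac{2d}{s}\quad\mbox{and}\quad r\ge\frac{dp'}{s},
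\end{equation}
together with a further condition for each affine subspace contained in the variety. They solved the problem for the moment curve and for the cone in three dimensions. Most later work concerns particular varieties, such as paraboloids (see Lewko \cite{Le26}), spheres (see Iosevich and Koh \cite{IK08} and Pham and Xue \cite{PX1,PX2}), and Hamming varieties (Cheong, Koh and Pham \cite{CKP19}). Much less is known for general varieties. Koh and Shen (\cite{KS1}) used Bezout's theorem to show that a plane curve with $\sim q$ points satisfies the $L^2-L^4$ estimate exactly when it contains no line, and in \cite{KS2} they treated homogeneous surfaces in three dimensions. Shkredov (\cite{Sh21}) obtained non-trivial estimates, which are not sharp, for a very general class of varieties.\\

In this paper we solve the problem, up to a factor $q^\varepsilon$, for all varieties in all dimensions, when $p\le2$ and $r$ is even. Let $R^*_V(p\to r)$ denote the norm of the extension operator of $V\subset\F_q^d$. Testing it on the characteristic functions of the sets $V\cap H$ gives the lower bound
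\begin{equation}\label{defK}
K_V(p\to r)=\max_H\left(\frac{|V\cap H|}{|V|}\right)^{1/p'}\left(\frac{q^d}{|H|}\right)^{1/r},
\end{equation}
where $H$ runs over the affine subspaces of $\F_q^d$ which meet $V$, including points and the whole space. Our main theorem says that there is no other obstruction.

\begin{theorem}\label{Main}
Let $1\le p\le2$ and let $r\ge2$ be an even integer. Let $V\subset\F_q^d$ be a non-empty variety of degree at most $\Delta$, and suppose that the characteristic of $\F_q$ exceeds a constant depending only on $d,\Delta,p,r$. Then, for every $\varepsilon>0$,
$$K_V(p\to r)\le R_V^*(p\to r)\le Cq^{\varepsilon}K_V(p\to r),$$
where $C$ depends only on $d,\Delta,p,r,\varepsilon$.
\end{theorem}

No smoothness, curvature or irreducibility is assumed. Throughout, $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\le CY$ with $C$ independent of the field, and $X\sim Y$ means $X\lesssim Y\lesssim X$. When the dimension of $V$ divides $d$, the critical exponent in (\ref{MTrange}) is even, and we obtain a statement for all exponents off the boundary of that range.

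\begin{theorem}\label{Full}
Let $s<d$ be a positive divisor of $d$. Let $V\subset\F_q^d$ be a variety of degree at most $\Delta$ with $|V|\sim q^s$, and suppose that the characteristic is large in terms of $d$ and $\Delta$. Then $R^*_V(p\to r)\lesssim1$ for all $p,r$ with $r>\max\{2d/s,\,dp'/s\}$ if and only if
\begin{equation}\label{sections}
|V\cap H|\lesssim|H|^{s/d}\quad\mbox{for every affine subspace }H\subset\F_q^d.
\end{equation}
\end{theorem}

\begin{remark}
Definitions are given in section \ref{section2}, and both theorems are proved in section \ref{section3}. For an absolutely irreducible curve in $\F_q^d$, condition (\ref{sections}) says only that the curve lies in no hyperplane. Thus every such curve has the same open range of estimates as the moment curve. For an absolutely irreducible surface in $\F_q^4$, it says that the surface lies in no hyperplane and contains no line of $\F_q^4$.

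We do not remove the factor $q^\varepsilon$, so the boundary of (\ref{MTrange}), which is known for plane curves by \cite{KS1}, is obtained only with this loss. Theorem \ref{Main} does not treat exponents $r$ which are not even. Our bound on the characteristic is not explicit, but some bound is needed: in characteristic $\ell$, the curve $x_2=x_1^\ell$ contains no line over $\overline{\F}_\ell$ and yet is an additive group.
\end{remark}

A closely related problem is to estimate the additive energy
$$E_k(A)=|\{(a_1,\dots,a_{2k})\in A^{2k}:a_1+\dots+a_k=a_{k+1}+\dots+a_{2k}\}|$$
of a finite subset $A$ of a variety. Non-trivial bounds for subvarieties of finite algebraic groups were given in \cite{Sh21}. Over $\mathbb R$, Jing and Wu proved that $E_2(A)\lesssim|A|^{2+\varepsilon}$ on algebraic surfaces in $\mathbb R^3$ without lines (see \cite{Hu26}). Hu (\cite{Hu26}) used polynomial partitioning to bound $E_2(A)$ on general real varieties in terms of a concentration parameter. For an algebraic set $\bV$ of positive dimension over an algebraically closed field, put
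$$\rho(\bV)=\max_{H}\frac{\dim(\bV\cap H)}{\dim H},$$
where $H$ runs over the affine subspaces of positive dimension which meet $\bV$.

\begin{theorem}\label{Energy}
Let $F$ be an algebraically closed field of characteristic zero, or let $F=\overline{\F}_\ell$ with $\ell$ large in terms of $d,\Delta,k$. Let $\bV\subset F^d$ be an algebraic set of positive dimension and degree at most $\Delta$. Then, for every $\varepsilon>0$ and every finite $A\subset\bV$,
$$E_k(A)\le C|A|^{e+\varepsilon},\qquad e=\max\left\{k,\ 2k-\frac1{\rho(\bV)}\right\},$$
where $C$ depends only on $d,\Delta,k,\varepsilon$. If $F=\overline{\F}_\ell$, the exponent $e$ is the best possible for every $\bV$.
\end{theorem}

For example, a hypersurface without lines has $\rho=(d-1)/d$, and so $E_2(A)\lesssim|A|^{3-\frac1{d-1}+\varepsilon}$. We do not claim sharpness in characteristic zero.

\begin{remark}
Theorem \ref{Energy} is proved in section \ref{section4}. All three theorems rest on two lemmas. Lemma \ref{entropy} replaces arbitrary functions by subvarieties of the set of solutions of the additive equation. It is a Brascamp--Lieb inequality with a small loss, in which subvarieties take the place of the subspaces in \cite{BCCT10}. An inequality of this kind was proposed by Slavov (\cite{Sl26}); see also \cite{Jo26}. The entropy formulation is that of Carlen and Cordero-Erausquin (\cite{CC09}), and the chain used in the proof is modelled on the Harder--Narasimhan filtration. Lemma \ref{conormal} then replaces subvarieties by affine subspaces. Its differential step is the classical computation behind projective biduality and Terracini's lemma (see \cite{Za93}).
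\end{remark}

\section{Notation and definitions for extension problems}\label{section2}

\subsection{Algebraic varieties}
In this subsection $F$ is a finite or an algebraically closed field. Algebraic sets $Y\subset\A^N$ are taken over the algebraic closure $\overline F$, and $\deg Y$ is the sum of the degrees of the irreducible components. If $\pi$ is a coordinate projection, $\pi Y$ denotes the Zariski closure of the image. A \emph{variety of degree at most $\Delta$ in $\F_q^d$} is a set $V=\bV\cap\F_q^d$, where $\bV\subset\A^d$ is an algebraic set defined over $\F_q$ with $\deg\bV\le\Delta$. A \emph{cell over $F$} is an algebraic set which is defined over $F$ and irreducible over $\overline F$. We shall use two standard results (see \cite{He83} and \cite{LW54}).

\begin{theorem}[Bezout's inequality]\label{Bezout}
We have $\deg(Y\cap Y')\le\deg Y\cdot\deg Y'$. Taking the image or the preimage under a coordinate projection does not increase the degree.
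\end{theorem}

\begin{theorem}[Lang--Weil]\label{LW}
Every algebraic set $Y\subset\A^N$ satisfies $|Y\cap\F_q^N|\le\deg Y\cdot q^{\dim Y}$. If $Y$ is a cell over $\F_q$, then $|Y\cap\F_q^N|=(1+O(q^{-1/2}))q^{\dim Y}$, with a constant depending only on $N$ and $\deg Y$.
\end{theorem}

Fix coordinate projections $\pi_1,\dots,\pi_r$ of $\A^N$. We call a point $x$ of a cell $Z$ \emph{regular} if, for every $j$, the fibre $Z\cap\pi_j^{-1}(\pi_jx)$ has dimension at most $\dim Z-\dim\pi_jZ$ at $x$. In this case the theorem on the dimension of fibres shows that every irreducible $Z'$ with $x\in Z'\subset Z$ satisfies
\begin{equation}\label{codim}
\dim Z-\dim Z'\ge\dim\pi_jZ-\dim\pi_jZ'.
\end{equation}

\begin{lemma}\label{cells}
There is an increasing function $\Theta(D)\ge D$, depending only on $N$ and $r$, with the following property. Every algebraic set $Y\subset\A^N$ of degree at most $D$ contains a family of at most $\Theta(D)$ cells over $F$, each of degree at most $\Theta(D)$, such that every point of $Y\cap F^N$ is a regular point of one of them.
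\end{lemma}

\begin{proof}
We use induction on $\dim Y$ and treat each of the at most $D$ irreducible components $Z$ separately. If $Z$ is not defined over $F$, then its $F$-points lie in the intersection of $Z$ with a different Galois conjugate. This intersection has smaller dimension and degree at most $D^2$, so the induction applies.

Suppose that $Z$ is defined over $F$, and put it in the family. Fix $j$. Choose coordinates $y$ among those of $\pi_j$ which form a transcendence basis of the function field of $\pi_jZ$. Complete them by $\dim Z-\dim\pi_jZ$ further coordinates $z$ to a transcendence basis for $Z$. For each remaining coordinate $x_i$, the projection of $Z$ to $(y,z,x_i)$ is a hypersurface of degree at most $D$ whose equation involves $x_i$. Let $g_i(y,z)\ne0$ be its leading coefficient in $x_i$. Where $\prod_ig_i\neq0$, the map from $Z$ to $(y,z)$ has finite fibres, so the fibres of $\pi_j$ have dimension at most $\dim Z-\dim\pi_jZ$. Hence the points of $Z$ which are not regular lie in a proper algebraic subset of degree at most $rND^2$, and the induction applies to it.
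\end{proof}

By Lemma \ref{cells} and Theorem \ref{LW}, a non-empty variety of bounded degree in $\F_q^d$ has $\sim q^c$ points for some integer $c\geq 0$.

\subsection{Extension problems for general algebraic varieties in $\F_q^d$}
We follow the normalization of \cite{MT04}. Fix a non-trivial additive character $\chi$ of $\F_q$, and let $d\sigma$ be the uniform probability measure on $V$. For $f:V\to\mathbb C$ and $m\in\F_q^d$, put
$$(fd\sigma)^\vee(m)=\frac1{|V|}\sum_{x\in V}\chi(m\cdot x)f(x).$$
Then $R_V^*(p\to r)$ is the norm of $f\mapsto(fd\sigma)^\vee$ from $L^p(V,d\sigma)$ to $L^r(\F_q^d,dm)$, where $dm$ is the counting measure. It does not increase when $p$ or $r$ increases, and $R_V^*(1\to\infty)=1$. We write $p'$ for the exponent dual to $p$.

\subsection{Necessary conditions for $R^*_V(p\to r)\lesssim1$}
Let $f$ be the characteristic function of $V\cap H$, and put $\mu=|V\cap H|/|V|$. Then $\|f\|_{L^p(V,d\sigma)}=\mu^{1/p}$. Moreover, $|(fd\sigma)^\vee(m)|=\mu$ at each of the $q^d/|H|$ frequencies for which $m\cdot x$ is constant on $H$. Therefore
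\begin{equation}\label{lower}
K_V(p\to r)\le R_V^*(p\to r)
\end{equation}
for all exponents.

\begin{remark}
It is not enough to consider the subspaces contained in $V$. The surface
$$\{(x,y,x^2,xy,y^2,x^3):x,y\in\F_q\}\subset\F_q^6$$
contains no line and lies in no hyperplane, so the conditions of \cite{MT04} allow the $L^2-L^6$ estimate. However, its section $x=0$ is a parabola in a plane, and (\ref{lower}) forces $r\ge8$ when $p=2$.

The restriction $p\le2$ in Theorem \ref{Main} cannot be dropped. For the parabola in $\F_q^2$ and $p>2$, the Plancherel theorem gives $R_V^*(p\to2)=q^{1/2}$, while $K_V(p\to2)\lesssim q^{1/p}$.
\end{remark}

\section{Proofs of Theorems \ref{Main} and \ref{Full}}\label{section3}
Throughout this section $r=2k$, $N=rd$, and $\alpha\in[1/2,1]$ is fixed. For an algebraic set $\bV\subset\A^d$ of degree at most $\Delta$, define
$$W=\{(a_1,\dots,a_r)\in\bV^r:a_1+\dots+a_k=a_{k+1}+\dots+a_r\}\subset\A^N.$$
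This set has degree at most $\Delta^r$. Let $\pi_j$ be the projection to $a_j$. For a cell $Z\subset W$, put
$$\Phi(Z)=\dim Z-\alpha\sum_{j=1}^r\dim\pi_jZ.$$
The values of $\Phi$ lie in the finite set $\Gamma=\{u-\alpha v:u,v\in\{0,1,\dots,N\}\}$. All constants may depend on $d,\Delta,r,\alpha$.

\subsection{From functions to subvarieties}
All random variables below take finitely many values. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information, both with natural logarithms.

\begin{lemma}\label{entropy}
For every $\varepsilon>0$ there are constants $D_\varepsilon$ and $C_\varepsilon$ with the following property. Let $F$ be finite or algebraically closed, and let $X$ be a random point of a finite set $S\subset W\cap F^N$. Suppose that $\Lambda\ge1$ and $\Lambda\ge\min\{\log|F|,\log|S|\}$. Then there is a cell $Z\subset W$ over $F$, of degree at most $D_\varepsilon$, such that
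$$\Ent(X)-\alpha\sum_{j=1}^r\Ent(\pi_jX)\le(\Phi(Z)+\varepsilon)\Lambda+C_\varepsilon.$$
\end{lemma}

\begin{proof}
We reveal $X$ through a decreasing chain of random cells. At step $i$ we are prepared to pay an amount $\lambda_i$ of information for each dimension removed.

Fix an integer $M\ge(N+r)/\varepsilon$. Constants in $O(1)$ may depend on $M$. Put
$$\lambda_i=\frac{i\Lambda}{M},\qquad\eta_{M+1}=1,\qquad\eta_i=\frac{\eta_{i+1}}{(N+2)M^2}\qquad(1\le i\le M).$$
Let $D_0=\Theta(\Delta^r)$ and $D_{u+1}=\Theta(D_u^2)$. By a \emph{random cell of level $u$} we mean a random variable whose value is always a cell in $W$ over $F$, of degree at most $D_u$, having $X$ as a regular point. The integer $u$ is not random. The cell need not be a function of $X$, and we enlarge the probability space when necessary.

\smallskip
\noindent\emph{Construction of the chain.}
Lemma \ref{cells} gives a random cell $Z_0$ of level $u_0=0$ with $\Ent(Z_0)\le\log D_0$. Let $1\le i\le M$, and suppose that $G_{i-1}=(Z_0,\dots,Z_{i-1})$ and $u_{i-1}$ have been chosen. For a random cell $Z\subset Z_{i-1}$ of level $u\ge u_{i-1}$, jointly distributed with $(X,G_{i-1})$, define
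$$J_i(Z,u)=\Inf(X;Z\mid G_{i-1})+\lambda_i\,\Ex\dim Z+\eta_i\Lambda(u-u_{i-1})\ge0.$$
Choose $(Z_i,u_i)$ so that $J_i$ is within $1$ of its infimum. At the end, put $Z_{M+1}=\{X\}$ and $u_{M+1}=u_M$. Write
$$e_i=\Ex\dim Z_i,\qquad e_{i,j}=\Ex\dim\pi_jZ_i.$$

Comparing $(Z_i,u_i)$ with $(Z_{i-1},u_{i-1})$ gives
\begin{equation}\label{cheap}
\Inf(X;Z_i\mid G_{i-1})+\eta_i\Lambda(u_i-u_{i-1})\le\lambda_i(e_{i-1}-e_i)+1\qquad(1\le i\le M).
\end{equation}
Since $\Lambda\geq 1$, it follows that
\begin{equation}\label{levels}
u_i-u_{i-1}\le(N+1)/\eta_i\qquad(1\le i\le M+1).
\end{equation}
Hence all the cells in the chain have degree at most a constant $D_\varepsilon$.

Now let $1\le i\le M$, and let $Z'\subset Z_i$ be any random cell of level $u'\ge u_i$. We have $J_i(Z',u')\ge J_i(Z_i,u_i)-1$, and the chain rule gives
$$\Inf(X;Z'\mid G_{i-1})\le\Inf(X;Z_i\mid G_{i-1})+\Inf(X;Z'\mid G_i).$$
Therefore
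\begin{equation}\label{costly}
\Inf(X;Z'\mid G_i)\ge\lambda_i\,\Ex(\dim Z_i-\dim Z')-\eta_i\Lambda(u'-u_i)-1.
\end{equation}

\smallskip
\noindent\emph{Upper bound for $\Ent(X)$.}
We have $\Ent(X\mid G_M)\le\Lambda e_M+O(1)$. If $\Lambda\ge\log|F|$, this follows from Theorem \ref{LW}. If $\Lambda\ge\log|S|$, it holds because a cell of dimension zero is a single point. The chain rule, (\ref{cheap}) and summation by parts now yield
\begin{equation}\label{upperH}
\Ent(X)\le\sum_{i=1}^M\lambda_i(e_{i-1}-e_i)+\Lambda e_M+O(1)=\frac\Lambda M\sum_{i=0}^{M-1}e_i+O(1).
\end{equation}

\smallskip
\noindent\emph{Lower bound for $\Ent(\pi_jX)$.}
Fix $j$ and $1\le i\le M$, and put $Y=\pi_jX$ and $P=\pi_jZ_{i+1}$. Let $\widetilde P$ be a random variable whose conditional law given $(X,G_i)$ is the conditional law of $P$ given $(Y,G_i)$. Then $(Y,G_i,\widetilde P)$ has the same law as $(Y,G_i,P)$. In particular $Y\in\widetilde P$ and $\deg\widetilde P\le D_{u_{i+1}}$. Since $\widetilde P$ and $X$ are independent given $(Y,G_i)$, we also have
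$$\Inf(X;\widetilde P\mid G_i)=\Inf(Y;P\mid G_i)\le\Inf(Y;Z_{i+1}\mid G_i).$$

The set $Z_i\cap\pi_j^{-1}\widetilde P$ contains $X$, and by Theorem \ref{Bezout} its degree is at most $D_{u_{i+1}}^2$. Apply Lemma \ref{cells} to this set, and let $Z'$ be the first cell of the resulting family in which $X$ is regular. Then $Z'\subset Z_i$ is a random cell of level $u'=u_{i+1}+1$. It takes only $O(1)$ values once $Z_i$ and $\widetilde P$ are known, so
$$\Inf(X;Z'\mid G_i)\le\Inf(X;\widetilde P\mid G_i)+O(1)\le\Inf(Y;Z_{i+1}\mid G_i)+O(1).$$
Since $X$ is regular in $Z_i$ and $\pi_jZ'\subset\widetilde P$, the inequality (\ref{codim}) gives
$$\Ex(\dim Z_i-\dim Z')\ge e_{i,j}-e_{i+1,j}.$$
Moreover, (\ref{levels}) gives $\eta_i(u'-u_i)\le\eta_i(N+2)/\eta_{i+1}=M^{-2}$. Inserting these three estimates in (\ref{costly}), we obtain
$$\Inf(Y;Z_{i+1}\mid G_i)\ge\lambda_i(e_{i,j}-e_{i+1,j})-\frac{\Lambda}{M^2}-O(1).$$
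By the chain rule, the left sides sum to at most $\Ent(Y)$. As $e_{M+1,j}=0$, it follows that
\begin{equation}\label{lowerH}
\Ent(\pi_jX)\ge\frac\Lambda M\sum_{i=1}^Me_{i,j}-\frac\Lambda M-O(1).
\end{equation}

Combining (\ref{upperH}) and (\ref{lowerH}), and using $e_0\le N$ and $\alpha\le 1$, we conclude that
$$\Ent(X)-\alpha\sum_{j}\Ent(\pi_jX)\le\frac\Lambda M\sum_{i=1}^M\Ex\,\Phi(Z_i)+\frac{(N+r)\Lambda}{M}+O(1).$$
We take for $Z$ a cell which maximizes $\Phi$ among the values of $Z_1,\dots,Z_M$.
\end{proof}

\subsection{From subvarieties to affine subspaces}
Put $\beta=r(1-\alpha)$. For a finite tuple $a$ in an extension of a field $K$, let $\dim(a/K)$ denote the transcendence degree of $K(a)$ over $K$. If $a=(a_1,\dots,a_r)$, where each $a_j$ is a $d$-tuple, put
$$\Phi(a/K)=\dim(a/K)-\alpha\sum_{j=1}^r\dim(a_j/K)\in\Gamma.$$

We recall three facts about a finitely generated extension $L/K$ in characteristic zero. First, for a tuple $v$ in $L$, the $L$-vector space $\{\delta v:\delta\in\Der_KL\}$ has dimension $\dim(v/K)$. Second, if $L$ is replaced by a finitely generated extension $L_1$, this space is replaced by its $L_1$-span. Third, an element of $L$ annihilated by every $\delta\in\Der_KL$ is algebraic over $K$.

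The next lemma is the key step. It is the only place where $\alpha\ge1/2$ is used.

\begin{lemma}\label{conormal}
Let $K$ be a field of characteristic zero, and let $L=K(a)$, where $a=(a_1,\dots,a_r)$ and
$$a_1+\dots+a_k=a_{k+1}+\dots+a_r\quad\mbox{in }L^d.$$
Then there are a purely transcendental extension $L'$ of $L$, a field $K\subset K'\subset L'$, an index $j$, and an affine subspace $H\subset\A^d$ defined over $K'$, such that $a_j\in H$ and
$$\Phi(a/K)\le\beta\dim(a_j/K')-\dim H.$$
\end{lemma}

\begin{proof}
Put $w=\dim(a/K)$ and $d_j=\dim(a_j/K)$. The tangent space
$$T_j=\{\delta a_j:\delta\in\Der_KL\}\subset L^d$$
has dimension $d_j$. Let $T=T_1+\dots+T_r$, and let $b=d-\dim T$. The vectors $(\delta a_1,\dots,\delta a_r)$ form a space of dimension $w$. It lies in the kernel of the signed sum map $T_1\oplus\dots\oplus T_r\to T$, which is onto. Hence
\begin{equation}\label{first}
w\le\sum_jd_j-d+b.
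\end{equation}

Next we choose a generic common normal vector. Let $n_1,\dots,n_b$ be a basis of the annihilator $T^\perp\subset L^d$, let $t_1,\dots,t_b$ be indeterminates, and put
$$\nu=t_1n_1+\dots+t_bn_b,\qquad L_1=L(t_1,\dots,t_b)=K(a,\nu).$$
Let $K_1$ be the algebraic closure of $K(\nu)$ inside $L_1$, so that $L_1=K_1(a)$. Put
$$\tau=\dim(\nu/K),\qquad w_1=\dim(a/K_1),\qquad c_j=\dim(a_j/K_1)\le d_j.$$
Computing the transcendence degree of $L_1/K$ in two ways gives
\begin{equation}\label{second}
w=w_1+\tau-b.
\end{equation}

We claim that each $a_j$ lies in an affine subspace $H_j$ of dimension $d-\tau$ defined over $K_1$. For every $\delta\in\Der_KL_1$, the vector $\delta a_j$ belongs to the $L_1$-span of $T_j$, and so
\begin{equation}\label{normal}
\nu\cdot\delta a_j=0.
\end{equation}
Let $\delta\in\Der_KL_1$ and $\delta'\in\Der_{K_1}L_1$, and note that $\delta'\nu=0$. Applying (\ref{normal}) to $\delta$, to $\delta'$ and to the derivation $[\delta,\delta']$, we find that
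$$0=\delta(\nu\cdot\delta'a_j)-\delta'(\nu\cdot\delta a_j)=\delta\nu\cdot\delta'a_j+\nu\cdot[\delta,\delta']a_j=\delta\nu\cdot\delta'a_j.$$
Consider the space $U=\{\delta\nu:\delta\in\Der_KK(\nu)\}\subset K(\nu)^d$, which has dimension $\tau$. Every such derivation extends to $L_1$. Hence, for each $n\in U$, we have $\delta'(n\cdot a_j)=n\cdot\delta'a_j=0$ for all $\delta'\in\Der_{K_1}L_1$. Thus $n\cdot a_j$ is algebraic over $K_1$, and therefore lies in $K_1$. This proves the claim, with
$$H_j=\{x:n\cdot x=n\cdot a_j\mbox{ for all }n\in U\}.$$

When we add (\ref{first}) and (\ref{second}), the number $b$ cancels. Since $1-2\alpha\le0$ and $c_j\le d_j$, we obtain
\begin{align*}
2\Phi(a/K)&\le(1-2\alpha)\sum_jd_j+w_1-(d-\tau)\\
&\le(1-2\alpha)\sum_jc_j+w_1-(d-\tau)\\
&=\Phi(a/K_1)+\Big[(1-\alpha)\sum_jc_j-(d-\tau)\Big].
\end{align*}
If $\Phi(a/K_1)\le\Phi(a/K)$, then $\Phi(a/K)$ is at most the expression in brackets. In this case the lemma holds with $L'=L_1$, $K'=K_1$ and $H=H_j$, where $j$ maximizes $c_j$. Otherwise $\Phi(a/K_1)>\Phi(a/K)$, and it suffices to prove the lemma for $L_1/K_1$ in place of $L/K$. This replacement can occur only finitely many times, because $\Gamma$ is finite.
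\end{proof}

We now transfer Lemma \ref{conormal} to finite fields. For a non-empty variety $V=\bV\cap\F_q^d$, put
$$B(V)=\max_H\frac{|V\cap H|^\beta}{|H|},$$
where $H$ runs over the affine subspaces of $\F_q^d$ which meet $V$.

\begin{lemma}\label{transfer}
For every $D$ there is a constant $C_D$ with the following property. If the characteristic of $\F_q$ is at least $C_D$ and $n\ge C_D$ is a prime, then every cell $Z\subset W$ over $\F_{q^n}$ of degree at most $D$ satisfies $q^{\Phi(Z)}\le C_DB(V)$.
\end{lemma}

\begin{proof}
Suppose not. Then for each integer $i$ there are a field $\F_{q_i}$ of characteristic at least $i$, a prime $n_i\ge i$, a variety $V_i$, and a cell $Z_i$ as in the statement, such that
\begin{equation}\label{contra}
q_i^{\Phi(Z_i)}>iB(V_i).
\end{equation}
Fix a non-principal ultrafilter; ``almost all $i$'' will refer to it. Let $F\subset K$ be the ultraproducts of the fields $\F_{q_i}\subset\F_{q_i^{n_i}}$. They have characteristic zero. An element of $\F_{q_i^{n_i}}$ has degree $1$ or $n_i$ over $\F_{q_i}$, and $n_i\to\infty$. Hence $F$ is algebraically closed in $K$.

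For algebraic sets given by boundedly many equations of bounded degree, inclusion, absolute irreducibility, dimension, and the dimensions of coordinate projections are described by first order conditions on the coefficients (see \cite{CDM92,DS84}). By \L o\'s's theorem, these properties pass between an ultraproduct and almost all of its factors. Thus the $\bV_i$ define an algebraic set $\bV$ over $F$, and the $Z_i$ define an absolutely irreducible subset $Z$ of the corresponding $W$, defined over $K$. Let $a$ be a generic point of $Z$ over $K$. Then $\Phi(a/K)=\Phi(Z_i)$ for almost all $i$, and $K$ is algebraically closed in $L=K(a)$.

Take $L',K',j,H$ from Lemma \ref{conormal}, and put $c=\dim(a_j/K')$ and $h=\dim H$. Since $L'/L$ is purely transcendental, $F$ is algebraically closed in $L'$. After a permutation of coordinates, $H$ is the graph $H_t$ of an affine map $\A^h\to\A^{d-h}$ whose tuple of coefficients $t$ lies in $K'$.

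Let $\mathcal X$ and $\mathcal T$ be the smallest algebraic sets defined over $F$ which contain $(t,a_j)$ and $t$, respectively. The set $\mathcal X$ is absolutely irreducible, because $F$ is algebraically closed in $F(t,a_j)$. Since $F(t)\subset K'$, we have
$$\dim\mathcal X-\dim\mathcal T=\dim(a_j/F(t))\ge c.$$
Every point $(t',x)\in\mathcal X$ satisfies $t'\in\mathcal T$ and $x\in\bV\cap H_{t'}$.

For almost all $i$ we therefore have sets $\mathcal X_i$ and $\mathcal T_i$ over $\F_{q_i}$ with the same properties, and with degrees bounded independently of $i$. By Theorem \ref{LW}, $\mathcal X_i$ has $\gtrsim q_i^{\dim\mathcal X}$ rational points, while $\mathcal T_i$ has $\lesssim q_i^{\dim\mathcal T}$. Hence some rational point $t'$ of $\mathcal T_i$ satisfies $|V_i\cap H_{t'}|\gtrsim q_i^c$. It follows that
$$B(V_i)\gtrsim q_i^{\beta c-h}\ge q_i^{\Phi(Z_i)}$$
for almost all $i$, with a constant independent of $i$. This contradicts (\ref{contra}).
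\end{proof}

The extension fields in Lemma \ref{transfer} allow us to remove the bound on the degree of $Z$. This is why the condition on the characteristic in our theorems does not depend on $\varepsilon$.

\begin{lemma}\label{allcells}
There is a constant $C_0$ such that, if the characteristic of $\F_q$ is at least $C_0$, then every cell $Z\subset W$ over $\F_q$ satisfies $q^{\Phi(Z)}\le C_0B(V)$.
\end{lemma}

\begin{proof}
Let $\gamma>0$ be the least distance between distinct elements of $\Gamma$. Take $D=D_{\gamma/2}$ from Lemma \ref{entropy}, and take $C_0=C_D$ from Lemma \ref{transfer}. Let $n\ge C_0$ be a prime, and let $X$ be uniformly distributed on the $\F_{q^n}$-points of $Z$. By Theorem \ref{LW}, as $n\to\infty$,
$$\Ent(X)-\alpha\sum_j\Ent(\pi_jX)\ge(\Phi(Z)-o(1))\log q^n.$$
Lemma \ref{entropy}, applied over $\F_{q^n}$ with $\Lambda=\log q^n$, gives a cell $Z'\subset W$ over $\F_{q^n}$ of degree at most $D$ such that $\Phi(Z')\ge\Phi(Z)-\gamma/2-o(1)$. For large $n$ this forces $\Phi(Z')\ge\Phi(Z)$. We finish by applying Lemma \ref{transfer} to $Z'$.
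\end{proof}

\subsection{Proof of Theorem \ref{Main}}
The lower bound is (\ref{lower}). For the upper bound, take $\alpha=1/p$, so that $\beta=r/p'$ and
\begin{equation}\label{KB}
K_V(p\to r)^r=q^d|V|^{-r/p'}B(V).
\end{equation}
Let $f$ be a non-zero function on $V$. By the orthogonality of characters,
\begin{equation}\label{expand}
\|(fd\sigma)^\vee\|_{L^r(\F_q^d,dm)}^r\le\frac{q^d}{|V|^r}\,\Sigma,\qquad\mbox{where}\quad\Sigma=\sum_{a\in W\cap\F_q^N}\ \prod_{j=1}^r|f(a_j)|.
\end{equation}
The diagonal terms show that $\Sigma>0$. Let $X$ take the value $a$ with probability $\Sigma^{-1}\prod_j|f(a_j)|$. Then
$$\log\Sigma=\Ent(X)+\alpha\sum_j\Ex\log|f(\pi_jX)|^p.$$
By Jensen's inequality,
$$\Ex\log|f(\pi_jX)|^p\le\log\sum_{x\in V}|f(x)|^p-\Ent(\pi_jX).$$
We apply Lemma \ref{entropy} with $\Lambda=\log q$, and then Lemma \ref{allcells}, to obtain
$$\Sigma\le Cq^\varepsilon B(V)\Big(\sum_{x\in V}|f(x)|^p\Big)^{r/p}=Cq^\varepsilon B(V)|V|^{r/p}\|f\|_{L^p(V,d\sigma)}^r.$$
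Together with (\ref{KB}) and (\ref{expand}), this gives $R_V^*(p\to r)^r\le Cq^\varepsilon K_V(p\to r)^r$, as required.\qed

\subsection{Proof of Theorem \ref{Full}}
We need two known results. The first is a standard consequence of the estimates of Weil and Deligne (see \cite{De80,Ko07}).

\begin{theorem}\label{Weil}
Let $Y\subset\A^d$ be a cell over $\F_q$ of degree at most $D$, and suppose that the characteristic is large in terms of $d$ and $D$. If $m\in\F_q^d$ and $m\cdot x$ is not constant on $Y$, then
$$\Big|\sum_{x\in Y\cap\F_q^d}\chi(m\cdot x)\Big|\le C(d,D)\,q^{\dim Y-\frac12}.$$
\end{theorem}

The second is a case of the Tomas--Stein lemma of Mockenhaupt and Tao (\cite{MT04}).

\begin{lemma}\label{TS}
Suppose that $|(d\sigma)^\vee(m)|\lesssim q^{-1/2}$ for all $m\ne0$. Then, for $r\ge2$ and $0<\theta<1$,
$$R_V^*(2\to r/\theta)\lesssim1+R_V^*(2\to r)^\theta q^{-(1-\theta)/4}.$$
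\end{lemma}

We may assume that $q$ is large. First suppose that (\ref{sections}) holds, and put $k=d/s$. Then $K_V(2\to2k)\lesssim1$, so Theorem \ref{Main} gives $R_V^*(2\to2k)\lesssim q^\varepsilon$ for every $\varepsilon>0$.

By Lemma \ref{cells}, $V$ is the set of rational points of a union of $O(1)$ cells of bounded degree. Since $|V|\sim q^s$, all of them have dimension at most $s$. The cells of smaller dimension, and the intersections of distinct cells, contain $O(q^{s-1})$ points in total. A cell of dimension $s$ has $\sim q^s$ rational points, so by (\ref{sections}) no function $m\cdot x$ with $m\in\F_q^d\setminus\{0\}$ is constant on it. Theorem \ref{Weil} therefore gives $|(d\sigma)^\vee(m)|\lesssim q^{-1/2}$ for $m\neq0$.

Taking $\varepsilon$ small in Lemma \ref{TS}, we see that $R_V^*(2\to r)\lesssim1$ for every $r>2d/s$. The case $p>2$ follows by monotonicity. For $1<p<2$, interpolation with $R_V^*(1\to\infty)=1$ gives the estimate for every $r>dp'/s$.

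Conversely, suppose that the extension estimates hold. Apply (\ref{lower}) with $p=2$ and $2/r=s/d-1/(2d^2)$. For an affine subspace $H$ of dimension $h$ which meets $V$, this gives
$$|V\cap H|\lesssim q^{s-\frac{2(d-h)}r}\le q^{\frac{sh}d+\frac1{2d}}.$$
On the other hand, $|V\cap H|\sim q^c$ for an integer $c$. Since $c-sh/d$ is an integer multiple of $1/d$ and $q$ is large, we must have $c\le sh/d$. This is (\ref{sections}).\qed

\section{Additive energy on varieties}\label{section4}
In this section we prove Theorem \ref{Energy}. Write $\rho=\rho(\bV)$. We use the notation of section \ref{section3} with $r=2k$ and $\alpha=e/(2k)$. Then $1/2\le\alpha<1$ and $\beta=2k-e\le1/\rho$. For given $d$ and $k$ there are only finitely many possible values of $\alpha$, so the dependence of the constants on $\alpha$ is harmless.

\subsection{Key estimate for the proof of Theorem \ref{Energy}}
\begin{lemma}\label{negative}
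Under the hypotheses of Theorem \ref{Energy}, every cell $Z\subset W$ over $F$ satisfies $\Phi(Z)\le0$.
\end{lemma}

\begin{proof}
Suppose first that $F$ has characteristic zero. Apply Lemma \ref{conormal} with $K=F$ to a generic point of $Z$. We obtain an affine subspace $H$, defined over an extension of $F$ and meeting $\bV$, such that
$$\Phi(Z)\le\beta\dim(\bV\cap H)-\dim H.$$
The affine subspaces with these values of $\dim H$ and $\dim(\bV\cap H)$ form a non-empty constructible family defined over $F$. Since $F$ is algebraically closed, one of them is defined over $F$. Thus $\dim(\bV\cap H)\le\rho\dim H$, and $\Phi(Z)\le0$.

Now let $F=\overline{\F}_\ell$. Choose a finite subfield $\F_q$ over which $\bV$ and $Z$ are defined and for which $V=\bV\cap\F_q^d$ is not empty. By Theorems \ref{Bezout} and \ref{LW}, we have $|V\cap H|\le\Delta|H|^\rho$ for every affine subspace $H\subset\F_q^d$. Hence $B(V)\le\Delta^\beta$, and Lemma \ref{allcells} gives $q^{\Phi(Z)}\le C_0\Delta^\beta$. As $q$ can be taken arbitrarily large, we conclude that $\Phi(Z)\le0$.
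\end{proof}

\subsection{Proof of Theorem \ref{Energy}}
Let $A\subset\bV$ be finite and non-empty, and let $X$ be uniformly distributed on $S=W\cap A^{2k}$. Then $\Ent(X)=\log E_k(A)$, and $\Ent(\pi_jX)\le\log|A|$ for each $j$. Apply Lemma \ref{entropy} with $\Lambda=1+2k\log|A|$ and with $\varepsilon/(2k)$ in place of $\varepsilon$. By Lemma \ref{negative},
$$\log E_k(A)\le2k\alpha\log|A|+\varepsilon\log|A|+O(1)=(e+\varepsilon)\log|A|+O(1).$$
This is the required upper bound.

It remains to prove sharpness when $F=\overline{\F}_\ell$. Choose an affine subspace $H$ of dimension $h\geq 1$ such that $c=\dim(\bV\cap H)=\rho h$, and choose a component $Y$ of $\bV\cap H$ of dimension $c\geq 1$. Let $\F_q$ be a large field over which $H$ and $Y$ are defined, and put $A=Y\cap\F_q^d$. Then $|A|\sim q^c$. The sums of $k$ elements of $A$ lie in a translate of $H\cap\F_q^d$, which has $q^h$ points. By the Cauchy--Schwarz inequality,
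$$E_k(A)\ge\frac{|A|^{2k}}{q^h}\sim|A|^{2k-\frac1\rho}.$$
The diagonal solutions give $E_k(A)\ge|A|^k$. Thus $E_k(A)\gtrsim|A|^e$ for arbitrarily large sets $A\subset\bV$.\qed

\end{document}
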